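\documentclass{article}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage{thmtools}
\usepackage{thm-restate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\code}[1]{\mbox{\normalfont\texttt{#1}}}
\newcommand{\Forest}{\code{Forest}}
\newcommand{\PotentialOrCycle}{\code{PotentialOrCycle}}
\newcommand{\Girth}{\code{Girth}}
\newcommand{\Report}{\code{Report}}
\newcommand{\head}{\operatorname{head}}
\newcommand{\tail}{\operatorname{tail}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\cR}{\mathcal{R}}

\title{A subquadratic approximation scheme for the girth\\ of weighted undirected graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
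Let $g$ be the girth of an undirected graph with $n$ vertices, $m$ edges and positive real edge lengths. For every \emph{real} $\alpha\ge 1$, we find a cycle of length at most $\alpha g$ deterministically in $O((m+\sqrt{mn}\cdot m^{1/\alpha})\log^3 n)=\Ot(m^{1+1/\alpha})$ time. In particular, for every $\eps>0$ the girth can be approximated within $1+\eps$ in $\Ot(m^{2-\eps/(1+\eps)})$ time. Earlier algorithms needed quadratic time for every ratio below~$2$, even when $m=O(n)$. In such graphs, they needed $\Ot(n^{1+4/(3\alpha)})$ time for the ratios $\alpha=\frac43,2,\frac83,\dots$~\cite{KRSVZ23,KRV26}, which we improve to $\Ot(n^{1+1/\alpha})$.
For graphs of any density and every real $k\ge1$, we also find in $\Ot(m+n^{1+1/k})$ time a cycle of length at most $kg+(k+2)M$, where $M$ is the largest edge length on a shortest cycle.
\end{abstract}

\tableofcontents
\clearpage

\section{Introduction}\label{sec:intro}

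The \emph{girth} $g$ of a graph is the minimum length of a cycle in it. Algorithms for computing it go back to Itai and Rodeh~\cite{IR78}. In a weighted undirected graph with $n$ vertices and $m$ edges, a shortest cycle can be found in $\Ot(mn)$ time\footnote{$\Ot(\cdot)$ hides factors polylogarithmic in $n$. Logarithms are to base $2$ unless a base is shown.} by running Dijkstra's algorithm from every vertex. Fast matrix multiplication helps in dense graphs with small integer lengths~\cite{RV11}. In sparse graphs, however, the best exact algorithms take essentially quadratic time.

This has led to a long line of approximation algorithms. For polynomially bounded integer lengths, Lingas and Lundell~\cite{LL09} obtained ratio $2$, and Roditty and Tov~\cite{RT13} ratio $4/3$, both in $\Ot(n^2)$ time. Ducoffe~\cite{Duc21} obtained ratio $2$ in $\Ot(m+n^{5/3})$ time. For real lengths, Kadria, Roditty, Sidford, Vassilevska Williams and Zwick~\cite{KRSVZ23} obtained ratio $4k/3$ in $\Ot(m+n^{1+1/k})$ time for every integer $k\ge1$. The best known trade-off is due to Kadria, Roditty and Vassilevska Williams~\cite{KRV26} and was derandomized by Kadria~\cite{Kad26}. It gives ratio $2k/3$ in $\Ot(m+n^{1+2/k})$ time for every integer $k\ge2$. Recently, Yablon~\cite{Yab26} showed how to estimate $g$ within any real factor $\alpha>1$ in $O(m^{1+2/(\alpha-1)}n^{1/(\alpha-1)})$ time. For a ratio below $2$, none of these algorithms runs in subquadratic time, even if $m=O(n)$.

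More is known for unweighted graphs of polylogarithmic girth. For these, Kadria et al.~\cite{KRSVZ22} find a cycle of length at most $4\lceil g/2\rceil-2\lfloor\eps\lceil g/2\rceil\rfloor$ in $\Ot(n^{1+1/(2-\eps)})$ time, and Roditty and Trabelsi~\cite{RT25} extend this continuous trade-off to all larger ratios. No comparable result was known for weighted graphs. One difficulty is that a ball of small radius may contain a huge tree of tiny edges, so the sizes of small balls say little about the sizes of large ones. We are thus led to the following question.
\begin{center}
\emph{How well can the girth of a sparse weighted undirected graph\\ be approximated in truly subquadratic time?}
\end{center}
We show that it can be approximated arbitrarily well.

\begin{restatable}[Girth approximation for every ratio]{theorem}{thmmain}\label{thm:main}
Let $G=(V,E,\ell)$, where $\ell:E\to(0,\infty)$, be a connected undirected graph of girth $g<\infty$. There is a deterministic algorithm that, given $G$ and a real $\alpha\ge1$, finds a cycle of length at most $\alpha g$ in time
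\[
O\big((m+\sqrt{mn}\cdot m^{1/\alpha})\log^3 n\big)\;=\;\Ot(m^{1+1/\alpha}).
\]
\end{restatable}

With $\alpha=1+\eps$, this is an approximation scheme that runs in $\Ot(m^{2-\eps/(1+\eps)})$ time. Edge lengths are only added and compared, and all other operations are on $O(\log n)$-bit words. For $m=O(n)$, the exponents of $n$ in the running times compare as follows.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|cccccc}
ratio & $1+\eps$ & $4/3$ & $5/3$ & $2$ & $8/3$ & $2k/3$\\ \hline
exact algorithm or \cite{KRSVZ23,KRV26} & $2$ & $2$ & $2$ & $5/3$ & $3/2$ & $1+2/k$\\
Theorem~\ref{thm:main} & $2-\frac{\eps}{1+\eps}$ & $7/4$ & $8/5$ & $3/2$ & $11/8$ & $1+3/(2k)$
\end{tabular}
\end{center}
At ratio $2k/3$, the improvement is polynomial whenever $m\le n^{1+\gamma}$ for a constant $\gamma<1/(k+3)$. For denser graphs we do not improve on~\cite{KRV26}.\footnote{For \emph{integer} $\alpha$, ratio $\alpha$ can also be obtained in $\Ot(mn^{1/\alpha})$ time by scanning all edges in the clusters of Thorup and Zwick~\cite{TZ05}. This gives nothing for $1<\alpha<2$. Theorem~\ref{thm:main} matches this bound at $\alpha=2$ and improves it by a factor of $(m/n)^{\min\{1/2-1/\alpha,\ \log_{m/n}n^{1/\alpha}\}}$ for larger $\alpha$.}

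We do not prove a matching lower bound for sparse graphs. We note, though, that for $m=\Theta(n^2)$ the exponent of $n$ in Theorem~\ref{thm:main} tends to $3$ as $\alpha$ increases to $4/3$, and that any ratio below $4/3$ detects triangles. A combinatorial algorithm that saved a fixed power of $n$ for all $m$ and all $\alpha<4/3$ would therefore refute the BMM hypothesis~\cite{VW18}.

The idea behind the theorem is easiest to see in a regular unweighted graph. If there is no cycle of length at most $\alpha g$, then at most $n$ paths of length $\alpha g/2$ leave a vertex. By regularity, only about $n^{1/\alpha}$ paths of length $g/2$ leave it, and a shortest cycle consists of two such paths. We recover this argument in an arbitrary weighted graph in three steps.
\begin{enumerate}
\item We compute a forest that contains all but $O(\log n)$ edges of every shortest cycle (Section~\ref{sec:forest}).
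\item In near-linear time, we find either a cycle of length at most $L$ or a \emph{potential}. A potential defines a non-backtracking random walk that goes around a shortest cycle, from any of its non-forest edges, with probability about $m^{-2g/L}$ (Section~\ref{sec:potential}).
\item From each vertex, we list the \emph{most likely} walks rather than the shortest ones. A reversibility identity shows that, from a suitable vertex, a shortest cycle splits into two walks of probability about $m^{-g/L}$ or more each (Section~\ref{sec:girth}).
\end{enumerate}

The second step is an algorithmic Moore bound, and it builds on known ideas. Alon, Hoory and Linial~\cite{AHL02} bounded the girth using non-backtracking walks, and Hsieh et al.~\cite{HMMP23} using the spectral radius of the non-backtracking matrix. In weighted graphs, the growth rate of these walks is called the volume entropy. Balacheff~\cite{Bal04} bounded its product with the girth, and Lim~\cite{Lim05} characterized it by a non-backtracking matrix with exponential weights. Our random walk is modeled on Parry's maximum entropy chain~\cite{Par64}. Exponential edge weights also appear, as sampling probabilities, in~\cite{Yab26}. The first step uses the suppression of degree-two vertices familiar from Erd\H{o}s and P\'osa~\cite{EP65}.

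In dense graphs, triangle detection stands in the way of a subquadratic approximation scheme. Our second theorem shows that the obstacle comes only from single edges that make up a sizable fraction of the cycle.

\begin{restatable}[Near-additive approximation]{theorem}{thmdense}\label{thm:dense}
Let $G$ be as in Theorem~\ref{thm:main}, let $C$ be any shortest cycle of $G$, and let $M$ be the largest edge length on $C$. There is a deterministic algorithm that, given $G$ and a real $k\ge1$, finds a cycle of length at most $kg+(k+2)M$ in $O(m\log n+n^{1+1/k}\log^4 n)$ time. If $G$ is unweighted, the term $m\log n$ can be dropped.
\end{restatable}

For example, a cycle of length at most $(1+\eps)g+(3+\eps)M$ is found in $\Ot(m+n^{2-\eps/(1+\eps)})$ time. For unweighted graphs, Theorem~\ref{thm:dense} gives the trade-off of~\cite{KRSVZ22,RT25}, up to an additive $O(k)$, with no restriction on the girth.

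\section{Preliminaries}\label{sec:prelim}

\subsection{Basic concepts}

Throughout, $G=(V,E,\ell)$ is a simple undirected graph with positive real lengths and $m\ge n\ge3$. These inequalities hold in every connected graph that has a cycle, and we make no other use of connectivity. Cycles are simple. We write $\delta(u,v)$ for the distance in $G$, and $\ell(W)$ for the length of a walk or cycle $W$. We fix the parameters
\[
\Lambda=\lceil\log n\rceil,\qquad H=4\Lambda,\qquad \beta=2^{-1/H},\qquad d=m/n .
\]
A walk is \emph{non-backtracking} if it never traverses an edge and then immediately traverses it in reverse. In a forest there is at most one non-backtracking walk from one given vertex to another.

We first describe the algorithms with exact real arithmetic, including exponentiation. Section~\ref{sub:arithmetic} removes this assumption. The following lemma is the classical Moore bound. In it, a loop and a pair of parallel edges count as cycles.

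\begin{lemma}\label{lem:moore}
Let $D\ge2$ be an integer. In a nonempty multigraph with at most $n$ vertices and minimum degree at least $D+1$, a cycle with at most $2\lceil\log_D n\rceil$ edges can be found in linear time.
\end{lemma}

\begin{proof}
Let $r=\lceil\log_D n\rceil$ and run a breadth-first search from any vertex. Some non-tree edge is incident to a vertex of depth less than $r$, as otherwise there would be more than $D^r\ge n$ vertices of depth $r$. This edge closes a cycle with at most $2r$ edges.
\end{proof}

\subsection{Balls}

We use the ball graphs of~\cite{KRSVZ23}. The graph $G_r(v)$ consists of the vertices $u$ with $\delta(v,u)\le r$ and the edges $(u,u')$ with $\min\{\delta(v,u),\delta(v,u')\}+\ell(u,u')\le r$. It contains every walk from $v$ of length at most $r$.

\begin{lemma}\label{lem:ball}
If $G_r(v)$ is not a tree, then a cycle of length at most $2r$ can be found in $O(m\log n)$ time.
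\end{lemma}

\begin{proof}
Run Dijkstra's algorithm from $v$. The shortest paths to the vertices of $G_r(v)$ form a spanning tree of $G_r(v)$. Any other edge $(u,u')$ of $G_r(v)$ closes a cycle of length at most $\delta(v,u)+\ell(u,u')+\delta(v,u')\le2r$.
\end{proof}

\subsection{Routes and cycle representation}\label{sub:routes}

Let $F$ be a forest in $G$ with vertex set $V$. We write $\delta_F(u,v)$ for the distance in $F$, which is $\infty$ if $u$ and $v$ lie in different trees. An \emph{arc} is an orientation of an edge that is \emph{not} in $F$. An arc $a$ leads from $\tail(a)$ to $\head(a)$, and $\bar a$ denotes its reverse. For a vertex $v$ and an arc $b$, let
\[
\delta_F(v,b)=\delta_F(v,\tail(b))+\ell(b).
\]

A \emph{route from $v$} is a sequence $\rho=(a_1,\dots,a_s)$ of $s\ge0$ arcs such that $\tail(a_1)$ is in the tree of $v$ and, for $1\le i<s$, the vertex $\tail(a_{i+1})$ is in the tree of $\head(a_i)$ and $a_{i+1}\ne\bar a_i$. The \emph{walk of $\rho$} starts at $v$, follows $F$ to $\tail(a_1)$, traverses $a_1$, follows $F$ to $\tail(a_2)$, and so on. It \emph{ends} at $\head(a_s)$, or at $v$ if $s=0$. This walk is non-backtracking and determines $\rho$. We denote its length by $\ell(\rho)$.

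If $\rho,\rho'$ are routes from the same vertex that end at $u,u'$, respectively, we let
\[
\val(\rho,\rho')=\ell(\rho)+\ell(\rho')+\delta_F(u,u').
\]

\begin{lemma}\label{lem:pair}
If $\rho\ne\rho'$ and $\val(\rho,\rho')<\infty$, then the union of the two walks and the path from $u$ to $u'$ in $F$ contains a cycle. Its length is at most $\val(\rho,\rho')$.
\end{lemma}

\begin{proof}
The walk of $\rho$ is empty or ends with an arc, so it remains non-backtracking when the forest path is appended to it. The resulting walk has the same endpoints as the walk of $\rho'$, but a different sequence of arcs. Hence the union is not a forest. Its total length is at most $\val(\rho,\rho')$.
\end{proof}

\subsection{Centroid decomposition}\label{sub:centroid}

We use the standard centroid decomposition of $F$. In each tree, choose a vertex $c$ whose removal leaves components of at most half the size, call this tree $F_c$, and recurse on the components. Every vertex lies in at most $\Lambda+1$ of the trees $F_c$. By considering the first vertex chosen on the path between $u$ and $u'$, we get
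\begin{equation}\label{eq:centroid}
\delta_F(u,u')=\min\{\delta_F(u,c)+\delta_F(c,u') \mid u,u'\in F_c\}.
\end{equation}
The decomposition, and the distances $\delta_F(u,c)$ for all $u\in F_c$, can be computed in $O(n\log n)$ time. Any distance in $F$ can then be evaluated in $O(\log n)$ time.

\section{Algorithm \texorpdfstring{$\Forest$}{Forest}}\label{sec:forest}

A shortest cycle may have many edges. In this section we choose $F$ so that few of them lie outside $F$.

\begin{lemma}\label{lem:forest}
In $O(m\log n)$ time, $\Forest(G)$ computes a forest $F$, a number $\tau>0$ and a cycle $C_0$ such that:
\begin{enumerate}
\item[(i)] $\tau\le g\le\ell(C_0)\le2\Lambda\tau$;
\item[(ii)] every cycle $C$ has at most $2\ell(C)/\tau$ edges outside $F$.
\end{enumerate}
In particular, every shortest cycle has at most $H$ edges outside $F$.
\end{lemma}

The \emph{core} of a graph is its maximal subgraph of minimum degree at least $2$. The edges of the core are partitioned into \emph{threads}, which are the maximal paths whose inner vertices have degree $2$ in the core. The two ends of a thread may coincide. A component of the core that is a cycle counts as one thread, with an arbitrary vertex serving as both ends. Note that a subgraph of minimum degree at least $2$ contains either all or none of the edges of a thread.

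We view each edge $e$ as a segment of length $\ell(e)$, so that every thread has a midpoint. $\Forest$ (Algorithm~\ref{alg:forest}) repeatedly cuts a longest thread at its midpoint.

\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{$\Forest(G)$}\label{alg:forest}
$F\gets G$; $i\gets0$\;
\While{$F$ has a cycle}{
  $i\gets i+1$; $K_i\gets$ the core of $F$\;
  $P_i\gets$ a longest thread of $K_i$; $x_i\gets$ the midpoint of $P_i$\;
  delete from $F$ an edge $e_i$ of $P_i$ that contains $x_i$\;
}
$i^*\gets\arg\min_i\ell(P_i)$; $\tau\gets\ell(P_{i^*})$\;
$C_0\gets$ a cycle of $K_{i^*}$ made of at most $2\Lambda$ threads\;
\Return $\langle F,\tau,C_0\rangle$\;
\end{algorithm}

\begin{proof}[Proof of Lemma~\ref{lem:forest}]
We start with (i). If a component of $K_{i^*}$ is a cycle, it can serve as $C_0$. Otherwise, replacing each thread by an edge gives a multigraph of minimum degree at least $3$, and Lemma~\ref{lem:moore} with $D=2$ yields $C_0$. Every thread of $K_{i^*}$ has length at most $\tau$, so $\ell(C_0)\le2\Lambda\tau$. Now let $e_i$ be the first deleted edge of a shortest cycle. This cycle lies in $K_i$ and contains $e_i$, so it contains $P_i$. Thus $\tau\le\ell(P_i)\le g$.

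For (ii), observe that $K_{i+1}\subseteq K_i$ and that $K_{i+1}$ contains no edge of $P_i$. Let $C$ be a cycle with $h$ edges outside $F$. If $h=1$, the claim follows from (i), so assume $h\ge2$. The points $x_i$ on these $h$ edges divide $C$ into $h$ segments. It suffices to show that each segment has length at least $\tau/2$.

Consider a segment between $x_i$ and $x_j$, where $i<j$. It consists of a part of $e_i$, a possibly empty path $Q$ of the final forest, and a part of $e_j$. Both $e_i$ and $e_j$ are in $K_i$, so $K_i\cup Q$ has minimum degree at least $2$. No edge of $Q$ is ever deleted, so the maximality of the core gives $Q\subseteq K_i$. Hence $e_i,Q,e_j$ is a non-backtracking walk in $K_i$ whose first edge is in $P_i$ and whose last edge is not. Such a walk can leave $P_i$ only at an end of $P_i$. The segment therefore contains the part of $P_i$ between $x_i$ and one of its ends, which has length $\ell(P_i)/2\ge\tau/2$.

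For the running time, we maintain the threads as the edges of a multigraph, store each of them as a linked list, and keep their lengths in a heap. Initially every edge of $G$ is a separate list. At the start, and after removing each $P_i$, we apply two rules for as long as possible. At a vertex of degree $1$, remove the incident list. At a vertex of degree $2$ where two different lists end, concatenate them. Every removal or concatenation reduces the number of lists and takes $O(\log n)$ time. Finding $e_i$ takes time linear in the size of $P_i$, and the threads $P_i$ are edge-disjoint. Finally, $K_{i^*}$ is rebuilt from $G-\{e_1,\dots,e_{i^*-1}\}$ in linear time.
\end{proof}

From now on, arcs and routes refer to the forest $F$ returned by $\Forest(G)$.

\section{Algorithm \texorpdfstring{$\PotentialOrCycle$}{PotentialOrCycle}}\label{sec:potential}

Let $L>0$ be a parameter, and define
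\[
w(x)=(4m)^{-2x/L},\qquad w(\infty)=0 .
\]
Thus $w(x+x')=w(x)w(x')$ and $w(L/2)=1/(4m)$. The \emph{weight} of a route $\rho$ is $w(\ell(\rho))$. Let $B$ be the following linear operator on vectors indexed by arcs:
\[
(Bz)(a)=\sum_{b\ne\bar a}w\big(\delta_F(\head(a),b)\big)\,z(b).
\]
A \emph{potential for $L$} is a positive vector $y$ such that $\beta By\le y$ in every coordinate.

\begin{lemma}\label{lem:potential}
In $O(m\log^2n)$ time, $\PotentialOrCycle(L)$ returns either a cycle of length at most $L$ or a potential for $L$.
\end{lemma}

The algorithm (Algorithm~\ref{alg:potential}) applies $B$ to the all-ones vector $t=O(\log^2n)$ times. By induction on $s$, the value $z_s(a)$ that it computes is the total weight of the routes from $\head(a)$ that have exactly $s$ arcs and do not begin with $\bar a$. Consequently, $Z(v)$ is the total weight of the routes from $v$ with at most $t$ arcs.

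\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{$\PotentialOrCycle(L)$}\label{alg:potential}
$t\gets H(\Lambda+3)$; $z_0\gets\mathbf{1}$\;
\lFor{$s\gets1$ \KwTo $t$}{$z_s\gets Bz_{s-1}$}
\lFor{$v\in V$}{$Z(v)\gets1+\sum_{s=0}^{t-1}\sum_b w(\delta_F(v,b))\,z_s(b)$}
$v^*\gets\arg\max_v Z(v)$\;
\lIf{$Z(v^*)>4n$}{\Return a cycle found by applying Lemma~\ref{lem:ball} to $G_{L/2}(v^*)$}
\Return $y=\sum_{s=0}^{t-1}\beta^sz_s$\;
\end{algorithm}

The next lemma shows that a large maximum of $Z$ can only occur next to a short cycle.

\begin{lemma}\label{lem:tree}
If $G_{L/2}(v)$ is a tree, then $Z(v)\le n+\frac12\max_uZ(u)$.
\end{lemma}

\begin{proof}
A non-backtracking walk from $v$ of length at most $L/2$ lies in the tree $G_{L/2}(v)$, so it is determined by its last vertex. Hence at most $n$ routes from $v$ have length at most $L/2$. Each of them has weight at most~$1$.

Consider a longer route from $v$ with at most $t$ arcs. Write its walk as $W_1,(u,u'),W_2$, where $W_1$ is the longest prefix of length at most $L/2$. The prefix $W_1$ is determined by $u$. The suffix $W_2$ is the walk of a route from $u'$ with at most $t$ arcs, possibly the empty route. The original route is therefore determined by the oriented edge $(u,u')$ and this route from $u'$, and its weight is at most $w(L/2)\,w(\ell(W_2))$. There are $2m$ oriented edges, so the longer routes have total weight at most $2m\cdot\frac1{4m}\cdot\max_uZ(u)$.
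\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:potential}]
We prove correctness under slightly weaker conditions than those tested by the algorithm. The slack is used in Section~\ref{sub:arithmetic}.

Suppose that $Z(v^*)>3n$ and $Z(v^*)\ge\frac34\max_uZ(u)$. If $G_{L/2}(v^*)$ were a tree, Lemma~\ref{lem:tree} would give $Z(v^*)\le n+\frac23Z(v^*)$, that is, $Z(v^*)\le3n$. So it is not a tree, and Lemma~\ref{lem:ball} finds a cycle of length at most $L$.

Suppose instead that $\max_uZ(u)\le8n$. Then $z_t(a)\le Z(\head(a))\le8n$ for every arc $a$, while $\beta^t=2^{-\Lambda-3}\le1/(8n)$. Therefore
\[
\beta By=\sum_{s=1}^{t}\beta^sz_s=y-\mathbf{1}+\beta^tz_t\le y .
\]
Since also $y\ge z_0=\mathbf 1$, the vector $y$ is a potential.

Section~\ref{sub:multiply} shows that each of the $t$ rounds, including its contribution to $Z$, takes $O(m)$ time. The total time is thus $O(m\log^2n)$.
\end{proof}

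\subsection{Applying \texorpdfstring{$B$}{B} in linear time}\label{sub:multiply}

The matrix of $B$ may be dense, so we apply it by dynamic programming over $F$. Given $z$, define for every oriented edge $(u,u')$ of $G$
\[
\varphi(u,u')=w(\ell(u,u'))\cdot
\begin{cases}
z(u,u') & \text{if $(u,u')$ is an arc,}\\[2pt]
\sum_{u''\ne u}\varphi(u',u'') & \text{if $(u,u')$ is in $F$,}
\end{cases}
\]
where $u''$ ranges over the neighbors of $u'$ in $G$. For an edge of $F$, induction shows that $\varphi(u,u')$ is the sum of $w(\delta_F(u,b))z(b)$ over the arcs $b$ whose tail is on the $u'$ side of that edge in its tree. Hence, for every vertex $v$ and every arc $(u,v)$,
\[
\sum_bw(\delta_F(v,b))\,z(b)=\sum_{u'}\varphi(v,u'),
\qquad
(Bz)(u,v)=\sum_{u'\ne u}\varphi(v,u').
\]
Root each tree. A bottom-up pass computes $\varphi$ on the edges oriented away from the root, and a top-down pass computes it on the edges oriented toward the root. At a vertex $v$, all sums that omit one neighbor are obtained from prefix and suffix sums in $O(\deg(v))$ time. The total time is $O(m)$, and no subtraction is used.

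\section{Girth approximation algorithm}\label{sec:girth}

We now prove our main result.

\thmmain*

Let $y$ be a potential for $L$. For arcs $a,b$, define
\[
p(a,b)=\beta\,w\big(\delta_F(\head(a),b)\big)\,\frac{y(b)}{y(a)}\quad\text{if }b\ne\bar a,
\qquad\qquad p(a,\bar a)=0 .
\]
The definition of a potential says exactly that $\sum_bp(a,b)\le1$. We may thus think of $p(a,b)$ as the probability that a random route takes $b$ after $a$. For the first arc of a route from $v$, we use
\[
q_v(b)=\max\Big\{\max_{a:\,\head(a)=v}p(a,b),\ \ \frac{[\tail(b)=v]}{d}\Big\},
\]
where $[\cdot]$ is $1$ if the condition holds and $0$ otherwise, and an empty maximum is $0$. The \emph{score} of a route $(a_1,\dots,a_s)$ from $v$ is
\[
q_v(a_1)\prod_{i=1}^{s-1}p(a_i,a_{i+1}),
\]
and the empty route has score $1$. Given a \emph{budget} $S\ge d$, let $\cR_S(v)$ be the set of routes from $v$ that have at most $H$ arcs and score at least $1/S$. All factors of a score are at most $1$, so $\cR_S(v)$ is closed under taking prefixes.

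Algorithm $\Girth$ (Algorithm~\ref{alg:girth}) first finds a potential for some $L$, together with a cycle $C_1$ that is barely longer than $L$. It then looks for the best pair of routes in the sets $\cR_S(v)$.

\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{$\Girth(G,S)$}\label{alg:girth}
$\langle F,\tau,C_1\rangle\gets\Forest(G)$\;
$j_0\gets\Lambda$; $j_1\gets4\Lambda^2$; $y\gets\PotentialOrCycle(\tau/2)$\;
\While{$j_1>j_0+1$}{
  $j\gets\lfloor(j_0+j_1)/2\rfloor$; $X\gets\PotentialOrCycle(j\tau/(2\Lambda))$\;
  \eIf{$X$ is a cycle}{$j_1\gets j$; $C_1\gets X$\;}{$j_0\gets j$; $y\gets X$\;}
}
$L\gets j_0\tau/(2\Lambda)$\;
\For{$v\in V$}{
  list $\cR_S(v)$, with respect to $L$ and $y$\;
  find distinct $\rho,\rho'\in\cR_S(v)$ that minimize $\val(\rho,\rho')$\;
}
$C_2\gets$ the cycle given by Lemma~\ref{lem:pair} for the best pair, if some pair has finite value\;
\Return the shorter of $C_1$ and $C_2$\;
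\end{algorithm}

Since $\tau/2<g$, the first call to $\PotentialOrCycle$ returns a potential. By Lemma~\ref{lem:forest}(i) and Lemma~\ref{lem:potential}, the binary search maintains that $y$ is a potential for $j_0\tau/(2\Lambda)$ and that $\ell(C_1)\le j_1\tau/(2\Lambda)$. As $j_0\ge\Lambda$, it ends with a potential for $L$ and with
\begin{equation}\label{eq:search}
\ell(C_1)\le(1+1/\Lambda)L .
\end{equation}

We begin by showing that few routes are listed.

\begin{lemma}\label{lem:count}
$\sum_{v\in V}|\cR_S(v)|\le n+4HSn$.
\end{lemma}

\begin{proof}
Let $a'_v$ and $a''_v$ be the arcs with head $v$ that have the smallest and the second smallest value of $y$. (If fewer than two arcs have head $v$, omit the corresponding terms below.) Among the arcs $a\ne\bar b$ with head $v$, the value $p(a,b)$ depends on $a$ only through the factor $1/y(a)$. Hence
\begin{equation}\label{eq:two}
\max_{a:\,\head(a)=v}p(a,b)=\max\{p(a'_v,b),\,p(a''_v,b)\}.
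\end{equation}
It follows that $\sum_bq_v(b)\le2+\deg(v)/d$. Since $\sum_bp(a,b)\le1$ for every $a$, the same bound holds for the total score of the routes from $v$ with exactly $s$ arcs, for each $s\ge1$. Thus $|\cR_S(v)|\le1+HS(2+\deg(v)/d)$. Now sum over $v$ and use $\sum_v\deg(v)=2dn$.
\end{proof}

The next lemma is the heart of the analysis. The probability of going around a cycle $C$ is about $w(\ell(C))$, because the potentials cancel. The lemma shows that a budget proportional to the \emph{square root} of $1/w(\ell(C))$ is enough to find $C$.

\begin{lemma}\label{lem:meet}
Let $C$ be a cycle with at most $H$ edges outside $F$. If $S\ge d$ and $S^2\ge2d/w(\ell(C))$, then there are a vertex $v$ and distinct routes $\rho,\rho'\in\cR_S(v)$ whose walks, together with the path in $F$ between their ends, traverse $C$ exactly once. In particular, $\val(\rho,\rho')=\ell(C)$.
\end{lemma}

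\begin{proof}
Orient $C$, let $a_0,\dots,a_{h-1}$ be its arcs in cyclic order, and let $a_h=a_0$. Here $1\le h\le H$. The part of $C$ between $a_i$ and $a_{i+1}$ is a path in $F$, of length $\sigma_i=\delta_F(\head(a_i),\tail(a_{i+1}))$, and $a_{i+1}\ne\bar a_i$. Define
\[
\mu_i=w(\ell(a_i))\,y(a_i)\,y(\bar a_i),
\]
and rotate the numbering so that $\mu_0=\min_i\mu_i$. By the definition of $p$,
\begin{equation}\label{eq:balance}
\mu_i\,p(a_i,a_{i+1})
=\beta\,w\big(\ell(a_i)+\sigma_i+\ell(a_{i+1})\big)\,y(\bar a_i)\,y(a_{i+1})
=\mu_{i+1}\,p(\bar a_{i+1},\bar a_i).
\end{equation}
For $0\le j\le h$, let
\[
f_j=\prod_{i=0}^{j-1}p(a_i,a_{i+1}),\qquad
\bar f_j=\prod_{i=j}^{h-1}p(\bar a_{i+1},\bar a_i).
\]
These are the probabilities of following $C$ forward from $a_0$ to $a_j$, and backward from $\bar a_h$ to $\bar a_j$. In $f_h$ the values of $y$ cancel, so
\[
f_h=\beta^h\,w(\ell(C))\ge w(\ell(C))/2\ge d/S^2 .
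\]
By~\eqref{eq:balance}, we have $\bar f_j=(\mu_j/\mu_h)\prod_{i=j}^{h-1}p(a_i,a_{i+1})$. Since $\mu_h=\mu_0\le\mu_j$, we get for every $j$ that
\begin{equation}\label{eq:product}
f_j\,\bar f_j=\frac{\mu_j}{\mu_0}\,f_h\ge\frac d{S^2}.
\end{equation}

Let $j$ be the largest index in $\{0,\dots,h-1\}$ with $f_j\ge d/S$. It exists because $f_0=1$. Let $v=\tail(a_0)=\head(\bar a_h)$, and consider the following routes from $v$:
\[
\rho=(a_0,\dots,a_j),\qquad\rho'=(\bar a_{h-1},\dots,\bar a_{j+1}),
\]
where $\rho'$ is empty if $j=h-1$. Each has at most $H$ arcs, and they are distinct since only $\rho$ contains $a_0$. They end at $\head(a_j)$ and $\tail(a_{j+1})$, respectively, so together with the forest path between these vertices they traverse $C$ exactly once.

It remains to bound their scores. As $q_v(a_0)\ge1/d$, the score of $\rho$ is at least $f_j/d\ge1/S$. If $\rho'$ is empty, its score is $1$. Otherwise, $q_v(\bar a_{h-1})\ge p(\bar a_h,\bar a_{h-1})$, so the score of $\rho'$ is at least $\bar f_{j+1}$. The choice of $j$ gives $f_{j+1}<d/S$, and~\eqref{eq:product} then gives $\bar f_{j+1}>1/S$.
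\end{proof}

We can now bound the approximation ratio. The constant in the next lemma leaves room for the rounding in Section~\ref{sub:arithmetic}.

\begin{lemma}\label{lem:ratio}
Let $\alpha\ge1$. If $S\ge\max\{d,\ 2^{12}\sqrt d\,m^{1/\alpha}\}$, then $\Girth(G,S)$ returns a cycle of length at most $\alpha g$.
\end{lemma}

\begin{proof}
If $\ell(C_1)\le\alpha g$, we are done. Otherwise,~\eqref{eq:search} gives $g/L<(1+1/\Lambda)/\alpha$. Put $g'=(1+1/\Lambda)g$. Then $g'/L\le1/\alpha+3/\Lambda$. Since $4m\le2n^2$, we have $(4m)^{1/\Lambda}\le8$, and so
\[
\sqrt{2d/w(g')}=\sqrt{2d}\,(4m)^{g'/L}\le\sqrt{2d}\cdot4m^{1/\alpha}\cdot8^3\le S .
\]
A shortest cycle has length at most $g'$, and by Lemma~\ref{lem:forest} it has at most $H$ edges outside $F$. By Lemma~\ref{lem:meet}, the algorithm finds a pair of value at most $g$. By Lemma~\ref{lem:pair}, $C_2$ is then a shortest cycle.
\end{proof}

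\begin{lemma}\label{lem:time}
For $S\ge d$, the running time of $\Girth(G,S)$ is $O(nS\log^3n)$.
\end{lemma}

\begin{proof}
The call to $\Forest$ and the $O(\log\Lambda)$ calls to $\PotentialOrCycle$ take $O(m\log^3n)$ time, and $m=nd\le nS$. Section~\ref{sub:list} shows that, after $O(m\log^2n)$ preprocessing time, a vertex $v$ is handled in $O(\deg(v)+|\cR_S(v)|\log n)$ time. By Lemma~\ref{lem:count}, this sums to $O(nS\log^2n)$. Only the best pair is expanded into walks. These have $O(Hn)$ edges, and a depth-first search of the union in Lemma~\ref{lem:pair} finds $C_2$.
\end{proof}

Theorem~\ref{thm:main} follows from Lemmas~\ref{lem:ratio} and~\ref{lem:time} with $S=\Theta(d+\sqrt d\,m^{1/\alpha})$, for which $nS=O(m+\sqrt{mn}\cdot m^{1/\alpha})$.

The proof gives more. The cycle $C_1$ does not depend on $S$, and the worse it is, the faster the girth can be computed \emph{exactly}.

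\begin{corollary}
In $O(m\log^3n)$ time one can find a cycle $C_1$ such that a shortest cycle can then be found in $O((m+\sqrt{mn}\cdot m^{g/\ell(C_1)})\log^3n)$ time.
\end{corollary}

\begin{proof}
Run $\Girth(G,S)$ for $S=d,2d,4d,\dots$, and stop when the returned length $\hat g$ satisfies $S^2\ge2d/w(\hat g)$. By Lemma~\ref{lem:meet}, $\hat g=g$ whenever $S^2\ge2d/w(g)$. Since always $\hat g\ge g$, the process stops precisely at the first such $S$. By~\eqref{eq:search}, $w(g)^{-1/2}=(4m)^{g/L}=O(m^{g/\ell(C_1)})$, and Lemma~\ref{lem:time} gives the time bound.
\end{proof}

\subsection{Listing and pairing routes}\label{sub:list}

Our basic operation is $\Report(u,\theta)$, which, for a vertex $u$ and $\theta>0$, returns all arcs $b$ with $w(\delta_F(u,b))\,y(b)\ge\theta$. To support it, we store for every tree $F_c$ of the centroid decomposition the arcs $b$ with tail in $F_c$, sorted in non-increasing order of $w(\delta_F(c,b))\,y(b)$. Building these lists takes $O(m\log^2n)$ time. To answer a query, we scan the list of every $F_c$ that contains $u$ for as long as
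\[
w(\delta_F(u,c))\cdot w(\delta_F(c,b))\,y(b)\ge\theta .
\]
By~\eqref{eq:centroid}, the arcs found are exactly the required ones. Each is found at most $\Lambda+1$ times, and duplicates are removed by marking. A query that returns $r$ arcs thus takes $O((1+r)\log n)$ time.

We list $\cR_S(v)$ as a tree of prefixes. Consider a route of score $s$ that has fewer than $H$ arcs and whose last arc is $a$. Its one-arc extensions in $\cR_S(v)$ are given by the arcs other than $\bar a$ returned by
\[
\Report\big(\head(a),\ y(a)/(\beta sS)\big).
\]
By~\eqref{eq:two}, the possible first arcs are those obtained in this way with $s=1$ and $a\in\{a'_v,a''_v\}$, together with all arcs with tail $v$, which qualify because $S\ge d$. We remove duplicates among the first arcs, so that every route is listed once. The score and length of a route are computed from those of its parent in $O(\log n)$ time.

To find the best pair, we take each route $\rho\in\cR_S(v)$, with end $u$, and offer the key $\ell(\rho)+\delta_F(u,c)$ to every $c$ with $u\in F_c$. Each $c$ keeps the two routes with the smallest keys. By~\eqref{eq:centroid}, the $c$ whose two keys have the smallest sum holds a pair of minimum value. Before moving on to the next vertex, we reset only the entries that were touched. The total time spent on $v$ is $O(\deg(v)+|\cR_S(v)|\log n)$.

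\subsection{Removing real arithmetic}\label{sub:arithmetic}

$\Forest$ and the computation of the values $\val(\rho,\rho')$ only add and compare lengths. Everywhere else we use rounded lengths. Let $\eta=\tau/(n\Lambda)$ and
\[
\hat\ell(e)=\eta\cdot\min\{\lceil\ell(e)/\eta\rceil,\ 2n\Lambda^2+1\}.
\]
The integer $\hat\ell(e)/\eta$ is found with $O(\log n)$ additions and comparisons, by comparing $n\Lambda\,\ell(e)$ with multiples of $\tau$. We use $\hat\ell$ in $\PotentialOrCycle$ and in the scores. This is allowed, since Lemmas~\ref{lem:potential}--\ref{lem:meet} hold for any forest and any positive lengths.

Two facts show that the rest of the analysis is unaffected. First, every $L$ that we try is at most $2\Lambda\tau=2n\Lambda^2\eta$. So every edge of a cycle returned by $\PotentialOrCycle(L)$ has $\ell(e)\le\hat\ell(e)$, and the true length of that cycle is at most $L$. Second, a shortest cycle $C$ has $\hat\ell(C)\le g+n\eta\le(1+1/\Lambda)g=g'$, which is the bound used in Lemma~\ref{lem:ratio}. The pair that Lemma~\ref{lem:meet} provides for $C$ has true value $g$.

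The weights, the vectors $z_s$, $Z$ and $y$, and the scores are stored as floating-point numbers with $O(\log n)$-bit mantissas and exponents. Weights are integer powers of $w(\eta)$, with polynomially bounded exponents. They are computed by repeated squaring for single edges, and by multiplication along the trees $F_c$ for centroid distances. The vectors are built by polynomially many additions of nonnegative numbers and multiplications by weights or powers of $\beta$. A score is a product of $O(H)$ such quantities and their reciprocals. There is no cancellation, so relative errors grow only by a polynomial factor. With sufficiently long mantissas, every computed quantity is therefore within $1\%$ of its exact value.

If the computed maximum of $Z$ exceeds $4n$, then $Z(v^*)>3n$ and $Z(v^*)\ge\frac34\max_uZ(u)$. Otherwise, $\max_uZ(u)\le8n$. These are the two cases in the proof of Lemma~\ref{lem:potential}. Finally, we list the routes using the threshold $1/(2S)$ on the computed scores. The resulting set contains $\cR_S(v)$ and is contained in $\cR_{4S}(v)$, so Lemmas~\ref{lem:ratio} and~\ref{lem:time} continue to hold.

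\section{Near-additive approximation in dense graphs}\label{sec:dense}

In this section we prove our second theorem.

\thmdense*

The idea is to keep only the shortest edges. If they include all of $C$, we run $\Girth$ on a sparse graph. If they do not, then there are many edges of length at most $M$, and these contain a cycle with few edges.

\begin{proof}
Sort the edges by length, and let $S=2^{14}n^{1/k}$. For every power of two $D$ with $2\le D\le2n^{1/k}$, let $G^{(D)}$ be the graph on $V$ formed by the first $m_D=\min\{m,nD\}$ edges. Note that $m_D\ge n$ and $m_D/n\le S$. For each $D$ we do the following.
\begin{enumerate}
\item Run $\Girth(G^{(D)},S)$.
\item If $m_D=nD$, repeatedly delete vertices of degree at most $D$ from $G^{(D)}$, and apply Lemma~\ref{lem:moore} to the remaining graph. This graph is nonempty, since deleting all vertices in this way would remove at most $(n-1)D$ edges.
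\end{enumerate}
We return the shortest cycle found. By Lemma~\ref{lem:time}, the running time is $O(m\log n+n^{1+1/k}\log^4n)$. In an unweighted graph no sorting is needed, and only $O(n^{1+1/k})$ edges are read.

For the analysis, let
\[
\gamma=\frac{2M}{k(g+M)},\qquad U=kg+(k+2)M=(1+\gamma)\,k(g+M).
\]
Since $0<M\le g$, we have $0<\gamma\le1/k$. The algorithm therefore tries a value $D$ with $n^\gamma\le D<2n^\gamma$. We show that a cycle of length at most $U$ is found for this $D$.

Suppose first that $C\subseteq G^{(D)}$, so that $G^{(D)}$ has girth $g$. Let $\alpha=U/g\ge1$. Then
\[
\frac\gamma2+\frac{1+\gamma}\alpha=\frac M{k(g+M)}+\frac g{k(g+M)}=\frac1k .
\]
As $m_D<2n^{1+\gamma}$, it follows that $2^{12}\sqrt{m_D/n}\cdot m_D^{1/\alpha}\le2^{12}\cdot2\sqrt2\cdot n^{1/k}\le S$. By Lemma~\ref{lem:ratio}, the first step returns a cycle of length at most $\alpha g=U$.

Suppose now that some edge of $C$ is missing from $G^{(D)}$. Then $m_D=nD$, and every edge of $G^{(D)}$ has length at most $M$. The second step finds a cycle with at most $2\lceil\log_Dn\rceil\le2/\gamma+2$ edges. Its length is at most $2M/\gamma+2M=k(g+M)+2M=U$.
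\end{proof}

\end{document}
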